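\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[DIV=11]{typearea}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\DontPrintSemicolon
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\id}{id}
\newcommand{\eps}{\varepsilon}

\title{Fully dynamic all-pairs shortest paths with\\ near-quadratic worst-case update time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to maintain the distance matrix of a directed graph with real edge weights and no negative cycles while nodes are inserted and deleted together with their edges. We ask for a bound on the time of every single update.

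Our main result is a randomized algorithm with worst-case update time $O(n^2\log^8 n)$ that is correct with high probability against an adaptive online adversary. One update can change $\Omega(n^2)$ distances, so this is optimal up to logarithmic factors. It improves the bounds $\tilde O(n^{2+2/3})$ of Abraham, Chechik, and Krinninger [SODA 2017] and $\tilde O(n^{2+1/2})$ of Mao [STOC 2024], and it refutes the conjecture that the exponent $2+1/2$ is optimal. The algorithm can report shortest paths and can be made Las Vegas. We also improve the best deterministic bound from $\tilde O(n^{2+41/61})$ to $\tilde O(n^{2+1/2})$.
\end{abstract}

\section{Introduction}

A fully dynamic algorithm for all-pairs shortest paths (APSP) keeps the distance matrix of a weighted directed graph up to date under a sequence of updates. Each update inserts or deletes one node with all of its incident edges; a change to a single edge can be expressed by two such updates. Deleting the center of a star changes almost every entry of the matrix, so $\Omega(n^2)$ time per update is necessary. Demetrescu and Italiano~\cite{DI04} matched this bound up to logarithmic factors in the \emph{amortized} sense.\footnote{The notation $\tilde O(\cdot)$ suppresses factors polylogarithmic in $n$.} We match it in the \emph{worst case}. Our guarantee holds against an adaptive online adversary, which may choose each update after seeing all earlier outputs, but has no access to the algorithm's random bits or memory.

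\begin{theorem}\label{thm:main}
Let $c\ge1$. The distance matrix of a directed graph with at most $n$ nodes, real edge weights, and no negative cycles can be maintained under node insertions and deletions by a randomized algorithm that spends $O(cn^2\log^8 n)$ time on every update. For every $T$ and every adaptive online adversary, the outputs of the first $T$ updates are all correct with probability at least $1-T/n^c$. The preprocessing time and the space are $\tilde O(cn^3)$.
\end{theorem}

The first subcubic worst-case bound, $\tilde O(n^{2+3/4})$, is due to Thorup~\cite{Tho05}. Abraham, Chechik, and Krinninger~\cite{ACK17} used randomization to obtain $\tilde O(n^{2+2/3})$. They identified $n^{2+1/2}$ as a barrier for the known approach, which rebuilds a data structure in cubic time every $\Delta$ updates and pays $\Delta n^2$ per update in between. Mao~\cite{Mao24} reached $\tilde O(n^{2+1/2})$, the best bound known to us, and stated the conjecture that no algorithm has worst-case update time $O(n^{2+1/2-\eps})$. Theorem~\ref{thm:main} disproves this conjecture. Our space bound is cubic, as in~\cite{DI04,ACK17}, whereas Mao's is $\tilde O(n^2)$.

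We start from a scheme of~\cite{ACK17}. Store paths from and to each root $v$, estimate the distance from $s$ to $t$ by the best concatenation at a common root, and spend $\tilde O(n)$ time on each stored path that a deletion destroys. To reach quadratic time, every node must lie on only $\tilde O(n)$ stored paths, regardless of how many edges these paths have. Moreover, this property has to survive the repairs. We achieve this with three ideas.

First, nodes carry \emph{prices} that grow exponentially with their congestion. We store only paths of constant price, and they need to compete only with paths of price at most $1$. All other shortest paths are hit by a small sample drawn in proportion to the prices, and the sampled nodes are passed on as roots to the next of $O(\log n)$ levels. A congested path with many nodes therefore costs us only a few new roots. Second, each level starts with \emph{fresh} prices. An inherited path that becomes expensive is bypassed while other paths are repaired, but is not itself replaced. Thus congestion adds up over the levels instead of multiplying, and repairs do not trigger further repairs. Third, we show how to find in $\tilde O(n^2)$ time paths from one source that exceed a price budget only slightly and are at least as short as all paths within the budget.

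\subsection{Additional results}

The subroutine just mentioned (Theorem~\ref{thm:budget}) is deterministic. With uniform prices it computes, in time $\tilde O(n^2/\eps)$ and for non-negative weights, paths with at most $(1+\eps)h$ nodes that are no longer than the shortest paths with at most $h$ nodes. The cost of such hop-bounded computations was singled out as the obstacle for weighted graphs in~\cite{ACK17}.

With the same asymptotic update time, our dynamic algorithm can report a shortest path in constant time per edge, still against an adaptive adversary (Section~\ref{sec:paths}). It can also be made to never err, in which case the time bound holds with high probability (Section~\ref{sec:vegas}).

We do not obtain near-quadratic time deterministically. We do prove the following, which improves the bound $\tilde O(n^{2+41/61})$ of Chechik and Zhang~\cite{CZ23}.

\begin{theorem}\label{thm:det}
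In the setting of Theorem~\ref{thm:main}, there is a deterministic algorithm with worst-case update time $O(n^{2+1/2}\log^{7/2}n)$.
\end{theorem}

\subsection{Recomputing from scratch}

Alman and Vassilevska Williams~\cite{AV26} recently showed that static APSP with polynomially bounded integer weights can be solved in time $O(n^{2.9995})$. This is still far above the dynamic bounds. Our algorithms use neither subcubic static algorithms nor fast matrix multiplication.

\subsection{Related work}

\paragraph{Fully dynamic algorithms.}
King~\cite{Kin99} gave fully dynamic APSP algorithms for small integer weights and used in- and out-trees rooted at the updated nodes. The amortized bound of~\cite{DI04} was refined by Thorup~\cite{Tho04}. For the worst case, Probst Gutenberg and Wulff-Nilsen~\cite{PW20} obtained $\tilde O(n^{2+5/7})$ deterministically, and $\tilde O(n^{2+2/3})$ with a Las Vegas algorithm in $\tilde O(n^2)$ space. They introduced a hierarchy in which each layer hands its congested nodes to the next. Mao's algorithm builds on this hierarchy, and our passing of sampled nodes is a fractional variant of it. Mao also showed that it helps to relax hop bounds by a constant factor; his subroutine finds those shortest $h$-hop paths that remain shortest when $2h$ hops are allowed. Bounds below $n^{2+1/2}$ were known for $(1+\eps)$-approximate distances~\cite{BN19}, and for unweighted graphs when the matrix is not kept explicitly, see for example~\cite{BKP26}.

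\paragraph{Restricted shortest paths.}
Shortest paths under a budget can be computed with exact weight and a $(1+\eps)$-violation of the budget in time $\tilde O(mn/\eps)$ on graphs with $m$ edges~\cite{GRKL01}. Ashvinkumar, Bernstein, and Karczmarz~\cite{ABK25} obtained near-quadratic time when the weight is approximated as well; see also the recent near-linear time approximation algorithm of Ashvinkumar~\cite{Ash26}. Our application tolerates no error in the weight. In our analysis, losses in the budget are charged to large disjoint sets of nodes. We take this idea from the partially dynamic single-source algorithms of Bernstein and Chechik~\cite{BC16} and of Probst Gutenberg, Vassilevska Williams, and Wein~\cite{PVW20}.

\section{Preliminaries}

Throughout, $n\ge2$ is a known upper bound on the number of nodes, and $L=\lceil\log n\rceil$, where logarithms are binary. Graphs are stored as adjacency matrices. A node that is deleted and inserted again counts as a new node. Hence any two versions of the graph induce the same subgraph on their common nodes. Paths are simple, and walks need not be. We write $w(P)$ for the weight of a walk and $d_G(s,t)$ for the distance from $s$ to $t$ in $G$. An undefined path has weight $\infty$. We only add, subtract, and compare weights, at unit cost, so all our algorithms also work with tuples of weights ordered lexicographically.

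A \emph{price function} $y$ assigns a non-negative number to each node. The price $y(P)$ of a path or set $P$ is the sum of the prices of its nodes. Our first ingredient is a weighted form of the sampling technique of Ullman and Yannakakis~\cite{UY91}.

\begin{lemma}\label{lem:sample}
Let $y$ have total price $Y>0$, and let $C$ consist of $\lceil\gamma Y\rceil$ independent draws from the distribution $y/Y$. A fixed set $Q$ is disjoint from $C$ with probability at most $e^{-\gamma y(Q)}$.
\end{lemma}
\begin{proof}
The probability is at most $(1-y(Q)/Y)^{\gamma Y}$.
\end{proof}

The second ingredient is exponential pricing, as used in online routing and multicommodity flow algorithms~\cite{AAP93,GK07}.

\begin{lemma}\label{lem:prices}
Let $\tau\ge n$. Each of at most $n$ nodes has a counter $\kappa(u)$, initially $0$, and the price $y(u)=2^{\lfloor\kappa(u)/\tau\rfloor}/n$. In each round at most $n$ sets of nodes are chosen, each of current price at most $4$. Then every counter grows by the number of these sets that contain its node. After $M$ sets have been chosen in total, every counter is at most $(L+4)\tau$ and the total price is at most $1+8M/\tau$.
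\end{lemma}
\begin{proof}
A counter grows only in rounds that start with $y(u)\le4$, which implies $\kappa(u)<(L+3)\tau$, and it then grows by at most $n\le\tau$. This gives the first bound.

Let $\phi(u)=2^{\kappa(u)/\tau}/n$, so that $y(u)\le\phi(u)\le2y(u)$. Initially $\sum_u\phi(u)\le1$. Suppose that $u$ lies in $m_u$ sets of a round. As $2^x-1\le x$ for $0\le x\le1$, the value $\phi(u)$ grows by at most $2y(u)m_u/\tau$. The sum $\sum_u y(u)m_u$ is the sum of the prices of the chosen sets. Hence $\sum_u\phi(u)$ grows by at most $8/\tau$ per set.
\end{proof}

Third, we use balanced search trees made persistent by path copying~\cite{DSST89}. An insertion or deletion takes $O(\log n)$ time and creates a new version of the tree while leaving the old version intact.

The last ingredient is needed only for Theorem~\ref{thm:det}. It follows by preprocessing a snapshot in the background every $\Delta$ updates and adding the recently inserted nodes with Floyd--Warshall iterations.

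\begin{lemma}[\cite{Tho05,ACK17}]\label{lem:reduction}
Suppose that a graph $G$ without negative cycles can be preprocessed deterministically in time $t_{\mathrm{pre}}$ so that, for any set $D$ of at most $2\Delta$ nodes, the distance matrix of $G\setminus D$ can be computed deterministically in time $t_{\mathrm{del}}$. Then there is a deterministic fully dynamic APSP algorithm with worst-case update time $O(t_{\mathrm{pre}}/\Delta+t_{\mathrm{del}}+\Delta n^2)$.
\end{lemma}

\section{Shortest paths under a budget}\label{sec:budget}

This section treats a static problem. We are given a directed graph on $N$ nodes with non-negative edge weights, a price function $y$, and a \emph{start value} $\sigma(v)\in\mathbb R\cup\{\infty\}$ for each node. The \emph{cost} of a walk $P$ with first node $u$ is $\cost(P)=\sigma(u)+w(P)$.

\begin{theorem}[Budgeted shortest paths]\label{thm:budget}
For $0<\eps\le1$, a deterministic algorithm running in time $O(\eps^{-1}N^2\log^2(2N/\eps))$ returns for every node $v$ at most one path $P_v$, which ends in $v$ and has finite cost, such that:
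\begin{enumerate}
\item $y(P_v)\le1+\eps$.
\item If $Q$ is a path of finite cost that ends in $v$ and has $y(Q)\le1$, then $P_v$ exists and $\cost(P_v)\le\cost(Q)$.
\end{enumerate}
\end{theorem}

\subsection{Algorithm description}

Delete all nodes of price greater than $1$. Let $H\ge2$ be the smallest power of two with $H\ge10N\log H/\eps$, so that $H=O(\eps^{-1}N\log(2N/\eps))$. Set
\[
h=H-2-2N\log H\qquad\text{and}\qquad\lambda(v)=\lfloor h\,y(v)\rfloor .
\]
The \emph{size} $\lambda(P)$ of a walk is the sum of $\lambda$ over its nodes, with multiplicity. We explore walks in the manner of Dijkstra's algorithm and accept a walk whenever its size is smaller than that of all walks accepted at its last node so far. Scanning all outgoing edges after each acceptance would take time $N^2H$. Instead we scan an edge only at selected times.

\paragraph{Labels and queue.}
Each node has a label $\ell(v)$, initially $H-1$. A priority queue holds walks ordered by cost. To \emph{offer} a walk $P$ ending in $v$, we discard it if $\lambda(P)\ge\ell(v)$ and insert it otherwise. Among queued walks with the same last node and the same size, only one of least cost is kept. At the start we offer the one-node path $v$ for each $v$ with $\sigma(v)<\infty$.

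An \emph{iteration} extracts a walk $P$ of least cost, say with last node $v$. If $\lambda(P)<\ell(v)$, we \emph{accept} $P$, set $\ell(v)=\lambda(P)$, and update the pools defined next. We stop when the queue is empty. The output $P_v$ is the first walk accepted at $v$, if any.

\paragraph{Tokens.}
Each node $v$ has an \emph{exit token} of value $\ell(v)$ and an \emph{entry token} of value $\ell(v)-\lambda(v)$. Values lie in $\{0,\dots,H-1\}$ and never increase. An \emph{interval} is a subset of this range of the form $J=\{a2^i,\dots,(a+1)2^i-1\}$ with integers $a\ge 0$ and $i\ge1$. An exit token \emph{visits} $J$ while its value is in the lower half of $J$, and an entry token visits $J$ while its value is in the upper half. Thus a token visits each interval at most once. As $H-1$ lies in no lower half, a visit of an exit token always begins with the acceptance of a walk. We say that the token \emph{carries} this walk in $J$.

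\paragraph{Pools.}
Each visitor of $J$ is either \emph{active} or \emph{waiting} in $J$. The \emph{pool} of $J$ consists of the active visitors and the last $|J|$ tokens whose visit ended while they were active. After an acceptance we first remove the tokens whose visits have ended and add the new visitors as waiting. Then we activate waiting tokens as long as $J$ has fewer than $|J|$ active visitors. The initial visitors are treated in the same way.

When a token is activated in $J$, we pair it with every token in the pool of $J$. If a pair consists of the exit token of $u$ and the entry token of $v$, and $(u,v)$ is an edge, we offer the walk carried by the exit token in $J$, extended by $(u,v)$.

\subsection{Correctness}

All prefixes of an accepted walk were accepted earlier. A walk that returns to a node $v$ therefore has size at least $\ell(v)$ and is never accepted. So accepted walks are paths. Their size is less than $H$, and their price is at most
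\[
\frac{H+N}{h}\le\frac{1+\eps/10}{1-4\eps/10}\le1+\eps .
\]
This proves the first item of Theorem~\ref{thm:budget}.

For the second item, we look at the configurations of the algorithm between iterations. For a number $T$, let \emph{moment $T$} be the first configuration in which the queue holds no walk of cost at most $T$. If $T\le T'$, then moment $T$ is not later than moment $T'$. Two facts follow directly from the definitions.
\begin{itemize}
\item[(a)] Every path accepted before moment $T$ has cost at most $T$.
\item[(b)] If a walk $P$ with last node $v$ and cost at most $T$ is offered before moment $T$, then $\ell(v)\le\lambda(P)$ at moment $T$.
\end{itemize}
The next claim shows that we can fail to use an edge only in a crowded interval.

\begin{claim}\label{cl:crowd}
Let $(u,v)$ be an edge and $T'=T+w(u,v)$. Suppose that the exit token of $u$ visits $J$ at moment $T$ and the entry token of $v$ visits $J$ at moment $T'$. Then more than $|J|$ distinct tokens visit $J$ in the configurations from moment $T$ to moment $T'$, inclusive.
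\end{claim}
\begin{proof}
Suppose that there are at most $|J|$ such tokens. Then no token waits in $J$ in any of these configurations. So the exit token of $u$ is active at moment $T$, and the entry token of $v$ is active at moment $T'$. Fewer than $|J|$ other tokens end their visit in between, so both tokens are in the pool at moment $T'$. A token never returns to a pool it has left. Hence, when the later of the two was activated, the other was in the pool, and we offered the path $P$ carried by the exit token, extended by $(u,v)$.

By (a), $P$ has cost at most $T$, so its extension has cost at most $T'$. By (b), $\ell(v)-\lambda(v)\le\lambda(P)$ at moment $T'$. But $\lambda(P)$ is in the lower half of $J$, while $\ell(v)-\lambda(v)$ is in the upper half. This is a contradiction.
\end{proof}

\begin{claim}\label{cl:reach}
If $Q=(v_1,\dots,v_k)$ is a path of finite cost with $y(Q)\le1$, then $\ell(v_k)\le H-2$ at moment $\cost(Q)$.
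\end{claim}
\begin{proof}
Let $T_j$ be the cost of $(v_1,\dots,v_j)$, so $T_1\le\dots\le T_k$. Let $a_j$ and $b_j=a_j+\lambda(v_j)$ be the values of the entry and exit tokens of $v_j$ at moment $T_j$. By (b), $a_1=0$. Call $j<k$ a \emph{jump} if $a_{j+1}$ exceeds all earlier terms of the sequence $a_1,b_1,a_2,b_2,\dots,a_k,b_k$. For a jump $j$, let $J_j$ be the smallest interval containing $b_j$ and $a_{j+1}$. Then $b_j$ is in its lower half and $a_{j+1}$ is in its upper half. By Claim~\ref{cl:crowd}, the set $W_j$ of tokens that visit $J_j$ from moment $T_j$ to moment $T_{j+1}$ has more than $|J_j|$ elements.

Let $j<j'$ be jumps such that $J_j$ and $J_{j'}$ are distinct and have the same cardinality. Since $a_{j'+1}>a_{j+1}$, the interval $J_{j'}$ lies entirely above $J_j$. From moment $T_{j+1}$ on, all tokens in $W_j$ have value at most $\max J_j$. As $T_{j'}\ge T_{j+1}$, the sets $W_j$ and $W_{j'}$ are disjoint. There are at most $2N$ tokens, so the intervals $J_j$ of any one cardinality cover at most $2N$ integers. All intervals $J_j$ together cover at most $2N\log H$ integers.

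For each integer $x$ with $0\le x<b_k$, consider the first term of the sequence that exceeds $x$. If it is some $b_j$, then $a_j\le x<b_j$, and there are at most $\lambda(Q)\le h$ such integers $x$ in total. If it is some $a_{j+1}$, then $j$ is a jump and $x\in J_j$. Therefore $b_k\le h+2N\log H=H-2$.
\end{proof}

By Claim~\ref{cl:reach}, some path is accepted at $v_k$ before moment $\cost(Q)$. In particular the first accepted path $P_{v_k}$ is, and by (a) its cost is at most $\cost(Q)$. This proves the second item.

\subsection{Running time}

A queued walk is represented by a pointer to an accepted path and one further node. Each node accepts at most $H$ paths, and each acceptance begins or ends $O(\log H)$ visits. Each token is activated at most once per interval $J$, which takes $O(|J|)$ time and offers. Since $\sum_J|J|=H\log H$, all of this amounts to $O(NH\log H)$ steps and offers.

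We implement the queue as a Fibonacci heap~\cite{FT87}, with a table indexed by last node and size. An offer then takes constant amortized time. Once a walk has been extracted, all later offers with the same last node and size are discarded. So there are at most $NH$ extractions, each taking $O(\log H)$ amortized time. Writing out the paths $P_v$ takes $O(N^2)$ time. The total is $O(NH\log H)$, which completes the proof of Theorem~\ref{thm:budget}.

\section{Shortest paths for batches of updates}\label{sec:main}

We now prove Theorem~\ref{thm:main} for non-negative weights. Section~\ref{sec:negative} removes this restriction. We use the parameters
\[
\gamma=\lceil(c+3)\ln n\rceil,\qquad\tau=64\gamma n,\qquad X=(L+1)(L+4)\tau=O(cn\log^3n).
\]

\subsection{Algorithm description}

\paragraph{States.}
A \emph{state} $S$ consists of a version $G$ of the graph, a set $C\subseteq V(G)$ of \emph{centers}, and two \emph{rows} of paths for each node $v$, their \emph{root}. For each node $x$, the out-row may hold a path $\pi^+(v,x)$ from $v$ to $x$ in $G$, and the in-row may hold a path $\pi^-(v,x)$ from $x$ to $v$ in $G$. Entries may be undefined. Paths are stored explicitly, with their weights and numbers of nodes.

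The state also has two families of persistent search trees. For each node $u$, an \emph{index} lists the stored paths that contain $u$. For each pair $(s,t)$, a tree holds the finite values among
\[
\delta(s,v,t)=w(\pi^-(v,s))+w(\pi^+(v,t)),\qquad v\in V(G),
\]
each tagged with $v$. Storing or removing one path affects $O(n)$ trees and takes $O(n\log n)$ time. We can make a working copy of a state in $O(n^2)$ time by copying the pointers to its paths and trees. Changes to the copy do not affect the original.

\paragraph{Batch updates.}
Algorithm~\ref{alg:batch} derives a state $S$ for a graph $G$ from a \emph{parent} state $S'$ for an earlier version $G'$. The inserted nodes and the surviving centers of the parent form the set $R$ of \emph{renewed} roots, whose rows are computed from scratch. In all other rows we replace only the paths that contain a deleted node. For each row, $A$ denotes the set of nodes that need a new path. In-rows are handled as out-rows of the reverse graph, so we describe out-rows only and drop the superscript.

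Rows are processed one at a time, with one set of counters and prices shared by all rows. A new path may begin with a surviving path of its row, provided that this path has price at most $2$. Nodes whose surviving path is more expensive join $A$ in the set $U$ on which we run Theorem~\ref{thm:budget}. We store the results only for the nodes of $A$.

\begin{algorithm}[t]
\caption{Deriving a state $S$ for $G$ from a state $S'$ for $G'$ with centers $C'$}\label{alg:batch}
$D\gets V(G')\setminus V(G)$;\quad $R\gets(V(G)\setminus V(G'))\cup(C'\cap V(G))$\;
\ForEach{row with root $v\in V(G)$}{
  \leIf{$v\in R$}{its set $A$ is $V(G)$}{its set $A$ is $\{x\in V(G)\mid\pi(v,x)\text{ meets }D\}$}
}
Copy $S'$ to $S$ and remove all paths that meet $D$ or have their root in $R$\;
$\kappa(u)\gets0$ for all $u\in V(G)$; throughout, $y(u)=2^{\lfloor\kappa(u)/\tau\rfloor}/n$\;
\ForEach{row, with root $v\in V(G)$ and set $A\neq\emptyset$}{
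  $U\gets A\cup\{x\mid\pi(v,x)\text{ is defined and }y(\pi(v,x))>2\}$\;
  \lForEach{$u\in U$}{$\sigma(u)\gets\min\{w(\pi(v,x))+w(x,u)\mid x\notin U,\ (x,u)\in E(G)\}$}
  \lIf{$v\in U$}{$\sigma(v)\gets0$}
  Apply Theorem~\ref{thm:budget} with $\eps=1$ to $G[U]$, $\sigma$, and $y$\;
  \ForEach{$x\in A$ for which a path $P_x$ is returned}{
    Let $u$ be the first node of $P_x$\;
    \lIf{$u\ne v$}{prepend to $P_x$ the stored path and the edge that attain $\sigma(u)$}
    Erase cycles and store the result as $\pi(v,x)$\;
  }
  Increase each $\kappa(u)$ by the number of paths just stored that contain $u$\;
}
$Y\gets y(V(G))$;\quad $C\gets$ the set of $\lceil\gamma Y\rceil$ independent draws from $y/Y$\;
\end{algorithm}

\paragraph{Schedule.}
Let $G^{(k)}$ be the graph after $k$ updates. For each \emph{level} $0\le i\le L$ and each multiple $k$ of $2^i$, we build a state $S(i,k)$ for $G^{(k)}$. We copy $G^{(k)}$ during update $k$ and spread the run of Algorithm~\ref{alg:batch} evenly over the updates $k,\dots,k+2^i-1$. Such a hierarchy of background computations is a standard route to worst-case bounds, see for example~\cite{NSW17,PW20}.

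On level $L$ the parent is the state of the empty graph, so $R=V(G^{(k)})$. On a level $i<L$ the parent is $S(i+1,k')$, where $k'$ is the largest multiple of $2^{i+1}$ with $k'+2^{i+1}\le k$. This parent is complete before update $k$, and
\begin{equation}\label{eq:lag}
k-k'\le3\cdot2^i .
\end{equation}
For the preprocessing we set $G^{(k)}=G^{(0)}$ for $k<0$ and run the schedule from $k=-3\cdot2^L$ to $k=0$, skipping states whose parent does not exist. By~\eqref{eq:lag}, all states $S(0,k)$ with $k\ge0$ are built.

\paragraph{Output.}
The state $S(0,k)$ is completed during update $k$. Let $G$ be its graph and $C$ its set of centers. We run Dijkstra's algorithm from and to each node of $C$ and output, for all $s$ and $t$,
\[
\delta(s,t)=\min\Bigl\{\min_{v\in V(G)}\delta(s,v,t),\ \min_{v\in C}\bigl(d_G(s,v)+d_G(v,t)\bigr)\Bigr\}.
\]

\subsection{Correctness}

Every finite output is the weight of a walk in the current graph, so we never underestimate a distance. For the other direction, fix an update $k$. Let $S_0=S(0,k)$, and let $S_{j+1}$ be the parent of $S_j$ for $j<L$. Denote by $G_j$, $R_j$, $C_j$, and $y_j$ the graph, the renewed roots, the centers, and the final prices of $S_j$. We set $y_j(u)=0$ for $u\notin V(G_j)$.

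For $v\in V(G_j)$, let $i\ge j$ be the smallest level with $v\in R_i$. It exists because a node that is not renewed belongs to the parent's graph, and $R_L=V(G_L)$. A path $Q$ that starts or ends in $v$ is \emph{light for $v$ in $S_j$} if, for all $j\le j'\le i$, it is a path of $G_{j'}$ and satisfies $y_{j'}(Q)\le1$.

\begin{claim}\label{cl:light}
If a path $Q$ from $v$ to $x$ is light for $v$ in $S_j$, then $w(\pi^+(v,x))\le w(Q)$ in $S_j$. The symmetric statement holds for paths from $x$ to $v$ and $\pi^-(v,x)$.
\end{claim}
\begin{proof}
We use downward induction on $j$ and consider the out-row of $v$ in the run that builds $S_j$. Prices never decrease during a run, so $Q$ has price at most $1$ when this row is processed. If $v\in R_j$, then $U=V(G_j)$ and $\sigma(v)=0$, and the claim follows from Theorem~\ref{thm:budget}.

Now let $v\notin R_j$. Every prefix of $Q$ is light for $v$ in $S_{j+1}$. By induction, for every node $z$ of $Q$ the path $\pi(v,z)$ of $S_{j+1}$ is defined and weighs at most as much as the prefix of $Q$ ending in $z$. If $z\notin A$, this path is kept in $S_j$. In particular we are done if $x\notin A$.

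Let $x\in A$, and let $Q'$ be the longest suffix of $Q$ that lies in $U$. If $Q'=Q$, then $v\in U$ and $\sigma(v)=0$. Otherwise $Q'$ is preceded by a node $z\notin U$, and the kept path $\pi(v,z)$ is considered in the definition of the start value of the first node of $Q'$. In both cases $\cost(Q')\le w(Q)$. By Theorem~\ref{thm:budget}, the path $P_x$ exists and $\cost(P_x)\le w(Q)$. The stored path arises by erasing cycles from a walk of weight $\cost(P_x)$.
\end{proof}

\begin{claim}\label{cl:cover}
Let $Q$ be a path from $s$ to $t$ in $G_0$ such that, for every $0\le j\le L$, either $y_j(Q)\le1$ or $Q$ meets $C_j$. Then $\delta(s,t)\le w(Q)$.
\end{claim}
\begin{proof}
This is clear if $Q$ meets $C_0$, so assume that it does not. If $j<L$ and $Q$ is a path of $G_j$ that avoids $R_j$, then $Q$ is a path of $G_{j+1}$ that avoids $C_{j+1}$, by the definition of $R_j$. Since $R_L=V(G_L)$, there is a smallest level $i$ such that $Q$ contains a node $v\in R_i$. For all $j\le i$, the path $Q$ lies in $G_j$ and avoids $C_j$, whence $y_j(Q)\le1$. So the two parts into which $v$ divides $Q$ are light for $v$ in $S_0$. Claim~\ref{cl:light} gives $\delta(s,v,t)\le w(Q)$.
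\end{proof}

\begin{claim}\label{cl:prob}
Against any adaptive online adversary, the outputs of the first $T$ updates are all correct with probability at least $1-T/n^c$.
\end{claim}
\begin{proof}
First let the update sequence be fixed. For a given update, choose one shortest path $Q$ for each pair of nodes joined by a path, independently of the random bits. The prices $y_j$ are determined before $C_j$ is drawn. By Lemma~\ref{lem:sample}, the probability that $y_j(Q)>1$ and $Q$ avoids $C_j$ is at most $e^{-\gamma}\le n^{-c-3}$. There are at most $n^2(L+1)\le n^3$ choices of $Q$ and $j$. By Claim~\ref{cl:cover}, the output is correct with probability at least $1-n^{-c}$.

For an adaptive adversary, fix its own random bits and consider the sequence of $T$ updates that it produces when it is always shown the true distance matrix. This sequence does not depend on our random bits. With probability at least $1-T/n^c$ our algorithm makes no error on it. In that event, by induction on the updates, the actual interaction produces exactly this sequence.
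\end{proof}

\subsection{Running time}

All bounds in this subsection hold for every outcome of the random choices.

\begin{claim}\label{cl:congestion}
In every state, each node lies on at most $X$ stored paths. If a run of Algorithm~\ref{alg:batch} stores at most $M$ paths, then it ends with $Y\le1+8M/\tau$.
\end{claim}
\begin{proof}
A new path is made from a path of price at most $2$ returned by Theorem~\ref{thm:budget} and at most one stored path, which has price at most $2$ because its last node is not in $U$. So each row is a round of Lemma~\ref{lem:prices}. This bounds $Y$, and it shows that one run stores at most $(L+4)\tau$ paths through any node. Every path of a state was stored by the run for that state or for one of its ancestors, and these are at most $L+1$ runs.
\end{proof}

\begin{claim}\label{cl:sizes}
Let $M_i=7\cdot2^iX$. A run on level $i$ removes at most $M_i$ paths, its sets $A$ have total cardinality at most $M_i$, and it produces at most $2^iX/n$ centers.
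\end{claim}
\begin{proof}
By Claim~\ref{cl:congestion}, both the number of removed paths and the total cardinality of the sets $A$ are at most $|D|X+2n|R|$. We use downward induction on $i$. On level $L$ this quantity is at most $2n^2\le M_L$. For $i<L$, let $I$ be the set of inserted nodes. By~\eqref{eq:lag}, $|D|+|I|\le3\cdot2^i$, and by induction $|C'|\le2^{i+1}X/n$. Since $2n\le X$,
\[
|D|X+2n|R|\le(|D|+|I|)X+2n|C'|\le3\cdot2^iX+4\cdot2^iX=M_i .
\]
On every level, Claim~\ref{cl:congestion} and the choice $\tau=64\gamma n$ now give
\[
|C|\le\gamma Y+1\le\gamma+1+\frac{M_i}{8n}=\gamma+1+\frac78\cdot\frac{2^iX}{n}\le\frac{2^iX}{n},
\]
where the last step uses $X/(8n)\ge8\gamma$.
\end{proof}

\begin{claim}\label{cl:time}
A run on level $i$ takes time $O(c\,2^in^2\log^7n)$.
\end{claim}
\begin{proof}
Note that $X/\tau=O(\log^2n)$, so $Y=O(2^i\log^2n)$. Copying the state takes $O(n^2)$ time. The indices of the nodes in $D$ yield the sets $A$. Removing and storing paths, including erasing cycles and updating counters, takes $O(M_in\log n)$ time.

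We maintain the current price of each surviving path of the parent. Initially it is the number of nodes of the path divided by $n$. When the price of a node changes, we update the at most $X$ paths in the parent's index for that node. The counters sum to at most $M_in$, so there are at most $M_in/\tau$ such changes. They take $O(M_in\log^2n)$ time in total. Each set $U$ can then be found in $O(n)$ time.

Every node of $U\setminus A$ is the last node of a surviving path of the parent that has price greater than $2$, and different rows involve different paths. Under the final prices, the surviving paths of the parent have total price at most $XY$, because each node lies on at most $X$ of them. Hence, summing over all rows,
\[
\sum|U|\le M_i+XY=O(2^iX\log^2n).
\]
For one row, the start values take $O(|U|n)$ time and Theorem~\ref{thm:budget} takes $O(|U|^2\log^2n)=O(|U|n\log^2n)$ time. Drawing the centers takes $O(n+\gamma Y\log n)$ time. The total is $O(2^iXn\log^4n)$, as claimed.
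\end{proof}

During one update, each of the $L+1$ levels copies the graph at most once and performs a $2^{-i}$ fraction of a run, where $i$ is the level. This takes $O(cn^2\log^8n)$ time. For the output we read the minimum of each tree in $O(\log n)$ time and spend $O(n^2)$ time on each of at most $X/n$ centers, which is within the same bound. The preprocessing consists of $O(n)$ steps of the schedule.

By~\eqref{eq:lag}, neither $S(i,k)$ nor any of its descendants is needed after update $k+3\cdot2^i$, and a state refers only to memory written by itself and its ancestors. So each level can cycle through a constant number of memory blocks, of size bounded by Claim~\ref{cl:time}, and the space is $\tilde O(cn^3)$. Together with Claim~\ref{cl:prob}, this proves Theorem~\ref{thm:main} for non-negative weights.

\section{Extensions and Additional Results}

\subsection{Negative edge weights}\label{sec:negative}

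We use Johnson's reweighting~\cite{Joh77}, as in~\cite{ACK17}. A potential $p$ is \emph{feasible} if the reduced weight $w(u,x)+p(u)-p(x)$ of every edge $(u,x)$ is non-negative. We compute one for the initial graph with the Bellman--Ford algorithm and maintain it in $O(n^2)$ time per update, as follows.

A deletion preserves feasibility. When $v$ is inserted, set $p(v)=\min_u(p(u)+w(u,v))$, or $p(v)=0$ if $v$ has no incoming edge. Now only edges leaving $v$ can have negative reduced weight. Every non-trivial path from $v$ uses exactly one of them, so after shifting them by a common constant, Dijkstra's algorithm computes $d_G(v,\cdot)$. Replace each $p(x)$ by $\min\{p(x),p(v)+d_G(v,x)\}$. This does not change $p(v)$. The result is feasible, because the first term of the minimum satisfies the required inequality on all edges not leaving $v$, and the second does so on all edges.

Each state keeps a feasible potential for its own graph, and all stored values refer to the original weights. We call Theorem~\ref{thm:budget} with the reduced weights and the start values $\sigma(u)-p(u)$, using $-p$ in the reverse graph. This shifts the costs of all paths ending in $x$ by the same amount $-p(x)$, so the guarantee of the theorem carries over to the original weights. Dijkstra's algorithm is treated likewise. The rest of Section~\ref{sec:main} uses only that erasing a cycle does not increase the weight. This completes the proof of Theorem~\ref{thm:main}.

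\subsection{Returning shortest paths}\label{sec:paths}

Reporting whichever shortest path the algorithm happens to store could reveal random bits to the adversary. Like~\cite{ACK17}, we avoid this by reporting a path that is determined by the graph. Give the nodes distinct identifiers $\id(v)\in\{1,\dots,n\}$ by a deterministic rule. The \emph{canonical path} from $s$ to $t$ is the lexicographically first sequence of identifiers among the shortest paths with fewest edges. By the usual exchange argument, subpaths of canonical paths are canonical. For a walk $P$ with at least one edge, let
\[
\key(P)=\bigl(w(P),\ \text{number of edges of }P,\ \id(\text{second node of }P)\bigr).
\]
For $s\ne t$, the canonical path has the lexicographically least key among all walks from $s$ to $t$.

Build a graph $\hat G$ from $G$ by adding a copy $\hat u$ of every node $u$. Each edge $(u,x)$ of $G$ gets the weight $(w(u,x),1,0)$, and we add an edge $(\hat u,x)$ of weight $(w(u,x),1,\id(x))$. This graph has no negative cycles, and one update of $G$ amounts to two updates of $\hat G$. For $s\ne t$, the distance from $\hat s$ to $t$ in $\hat G$ is the key of the canonical path from $s$ to $t$. So Theorem~\ref{thm:main}, applied to $\hat G$, maintains the second node of every canonical path. Following these pointers lists the path in constant time per edge. All answers are functions of the distance matrix of $\hat G$, so the guarantee against an adaptive adversary is preserved.

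\subsection{Las Vegas algorithm}\label{sec:vegas}

\begin{theorem}
There is a variant of the algorithm of Theorem~\ref{thm:main} whose outputs are always correct. Against an adaptive adversary that sees the outputs, each update takes time $O(cn^2\log^8n)$ with probability at least $1-1/n^c$.
\end{theorem}
\begin{proof}
Run the algorithm on $\hat G$ with parameter $2c+3$ in place of $c$. For each node $t$ of $G$, let every $s\ne t$ with $\delta(\hat s,t)<\infty$ point to the node named by the third coordinate of $\delta(\hat s,t)$. The nodes whose pointers lead to $t$ form a tree. We call its paths towards $t$, including the one-node path, \emph{tree paths}. With the notation of Claim~\ref{cl:cover}, a path is \emph{caught} if it meets $C_j$ for every $j$ for which its $y_j$-price exceeds $1/2$. After each update of $G$ we test whether all tree paths and all one-node paths $\hat s$ are caught. Traversing each tree once per level, this takes $O(n^2\log n)$ time. If the test fails, we obtain this update's output from the Floyd--Warshall algorithm on $\hat G$.

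Let $Q$ be the canonical path from $s$ to $t\ne s$, and let $Q'$ be $Q$ without its first node. If $\hat s$ and $Q'$ are caught, then their concatenation satisfies the hypothesis of Claim~\ref{cl:cover}, so $\delta(\hat s,t)=\key(Q)$. If the test passes, this applies to all $Q$ by induction on the number of edges: the pointers along $Q'$ are correct, so $Q'$ is a tree path and is caught. Hence the output is always correct.

Conversely, if all canonical paths and all nodes $\hat s$ are caught, then all pointers are correct, all tree paths are canonical, and the test passes. Since the outputs are always correct, the update sequence is independent of our random bits. By Lemma~\ref{lem:sample}, each of these at most $n^2+n$ paths violates the condition on a given level with probability at most $e^{-\gamma/2}\le(2n)^{-c-3}$. A union bound finishes the proof.
\end{proof}

\subsection{Deterministic algorithm}\label{sec:det}

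To prove Theorem~\ref{thm:det}, we show that a graph $G$ without negative cycles can be preprocessed in time $O(n^3\log^3n)$ so that the distances in any $G\setminus D$ can be computed in time $O((|D|+1)n^2\log^4n)$. Lemma~\ref{lem:reduction} with $\Delta=\lceil\sqrt{n/\log n}\rceil$ then gives the theorem. We follow~\cite{PW20} in repairing destroyed paths by concatenation at a hitting set, and \cite{Kin99,Zwi02} in computing hitting sets from paths already found. Prices take the place of hop counts. We write $y^\circ(P)$ for the price of the interior nodes of $P$.

\paragraph{Preprocessing.}
For each power of two $r$ with $1\le r\le n$ we build the following table.

\begin{claim}\label{cl:table}
In time $O(n^3\log^2n)$ we can compute prices $y_r$ of total $O(r)$ and possibly undefined paths $P_r(s,t)$ from $s$ to $t\ne s$ with two properties. If $Q$ is a path from $s$ to $t$ with $y_r^\circ(Q)\le1$, then $P_r(s,t)$ is defined and $\key(P_r(s,t))\le\key(Q)$. Each node is interior to $O(n^2\log n/r)$ of the paths.
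\end{claim}
\begin{proof}
Use the prices of Lemma~\ref{lem:prices} with $\tau=n^2/r$, and process the sources $s$ one at a time. Apply Theorem~\ref{thm:budget} with $\eps=1$ to $G\setminus\{s\}$, with weights $(w(u,x),1,0)$ and start values $(w(s,x),1,\id(x))$ at the out-neighbors $x$ of $s$. Negative weights are handled by a feasible potential, as in Section~\ref{sec:negative}. For each $t$, take the walk of least key among the edge $(s,t)$ and the walks $s,P_x,t$ for the edges $(x,t)$. Cut it at the first occurrence of $t$ to obtain $P_r(s,t)$. The interiors of these paths have price at most $2$ and form one round of Lemma~\ref{lem:prices}. Let $y_r$ be the final prices. The lemma gives the bounds on the total price and on congestion. As prices only grow, Theorem~\ref{thm:budget} applied to the interior of $Q$ gives $\key(P_r(s,t))\le\key(Q)$.
\end{proof}

For each $r$ and each node we also list the paths $P_r(s,t)$ to which the node is interior.

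\paragraph{Batch deletions.}
From now on canonical paths refer to $G\setminus D$. For distinct $s,t\notin D$ we maintain an estimate $\delta(s,t)$ that is either $\infty$ or the key of a walk from $s$ to $t$ in $G\setminus D$. Estimates only decrease. An estimate is \emph{exact} if it equals the key of the canonical path. We say that $\delta$ is \emph{complete for} a price function $z$ if $\delta(s,t)$ is exact whenever the canonical path $Q$ from $s$ to $t$ has $z^\circ(Q)\le1$.

\begin{claim}\label{cl:hit}
Let $\delta$ be complete for $z$, and let $Z\ge 1$ be an upper bound on the total price of $z$. In time $O(n^2\log^2n)$ we can find a set $B$ of $O(Z\log n)$ nodes that contains an interior node of every canonical path $Q$ with $z^\circ(Q)>1$.
\end{claim}
\begin{proof}
Define tree paths from the third coordinates of $\delta$ as in Section~\ref{sec:vegas}. Call a tree path \emph{heavy} if its $z$-price, including its endpoints, exceeds $1$. Given $Q$, take a minimal subpath $Q'$ of its interior with $z(Q')>1$. All suffixes of $Q'$ are canonical and have interior price at most $1$. So the pointers along $Q'$ are correct, and $Q'$ is a heavy tree path. It therefore suffices to hit the at most $n^2$ heavy tree paths.

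We proceed in passes. Suppose that $k>0$ heavy paths are not yet hit when a pass begins. Go through all nodes, and add a node to $B$ if it lies on at least $k/(2Z)$ heavy paths that are still not hit. The pass adds at most $2Z$ nodes. Afterwards each node lies on fewer than $k/(2Z)$ of the remaining heavy paths. Their total price, and hence their number, is then at most $k/2$. So $O(\log n)$ passes suffice.

In each tree, the paths through a node are those starting in its subtree, which is a range in preorder. For each tree we keep the starting nodes of the remaining heavy paths in a search tree that supports range counting. Testing a node takes $O(n\log n)$ time, and each path is removed once, in $O(\log n)$ time.
\end{proof}

Initialize $\delta$ with the keys of the edges of $G\setminus D$. It is then complete for the constant prices $z=2$. We run one stage for each $r$, in decreasing order, which makes $\delta$ complete for $y_r$. At the start of the stage, $\delta$ is complete for prices $z$ of total $O(r)$, namely $y_{2r}$ or, in the first stage, the constant prices. Call a pair \emph{broken} if $P_r(s,t)$ has an interior node in $D$. The stage has three steps.
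\begin{enumerate}
\item Compute the set $B$ of Claim~\ref{cl:hit} for $z$.
\item For each pair that is not broken and has a path $P_r(s,t)$, replace $\delta(s,t)$ by $\key(P_r(s,t))$ if this is smaller.
\item Repeat $L$ times: for each broken pair $(s,t)$ and each $v\in B\setminus\{s,t\}$, concatenate $\delta(s,v)$ and $\delta(v,t)$, and replace $\delta(s,t)$ by the result if it is smaller. To concatenate two keys, add their first two coordinates and keep the third coordinate of the first key.
\end{enumerate}

Consider a canonical path $Q$ with $y_r^\circ(Q)\le1$, and note that its subpaths are of the same kind. If its pair is not broken, its estimate is exact after step~2. For all such $Q$, we show by induction on $k$ that the estimate is exact after $k$ repetitions of step~3 if $Q$ has fewer than $2^k$ interior nodes in $B$. For $k=0$ we have $z^\circ(Q)\le1$, so the estimate was exact before the stage. For $k>0$ and a broken pair with an interior node in $B$, split $Q$ at the median such node and apply the induction hypothesis to both parts. Taking $k=L$ shows that $\delta$ is complete for $y_r$.

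There are $O(|D|n^2\log n/r)$ broken pairs and $|B|=O(r\log n)$, so a stage takes $O((|D|+1)n^2\log^3n)$ time. After the stage $r=1$ we run one more stage with $z=y_1$, in which all pairs count as broken. Here $|B|=O(\log n)$, so this takes $O(n^2\log^2n)$ time, and the same induction now applies to all canonical paths. This proves Theorem~\ref{thm:det}.

\section{Conclusions}

For randomized algorithms that maintain the distance matrix explicitly, the worst-case update time of fully dynamic APSP is $n^2$ up to logarithmic factors, just as the amortized update time is. We have not tried to minimize the power of the logarithm.

Two questions remain open. The first is whether $\tilde O(n^2)$ can be achieved deterministically. Our centers have to hit shortest paths that emerge only after later deletions. The deterministic algorithm instead chooses its hitting sets once the deletions are known, and we do not know how to restore its congestion bounds without a full rebuild. The second question is whether the space can be reduced to $\tilde O(n^2)$, as in~\cite{PW20,Mao24}, while keeping the update time.

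\begin{thebibliography}{GRKL01}
\small
\bibitem[AAP93]{AAP93} B.~Awerbuch, Y.~Azar, and S.~Plotkin. Throughput-competitive on-line routing. FOCS 1993.
\bibitem[ABK25]{ABK25} V.~Ashvinkumar, A.~Bernstein, and A.~Karczmarz. Faster approximation algorithms for restricted shortest paths in directed graphs. SODA 2025. arXiv:2410.17179.
\bibitem[ACK17]{ACK17} I.~Abraham, S.~Chechik, and S.~Krinninger. Fully dynamic all-pairs shortest paths with worst-case update-time revisited. SODA 2017. arXiv:1607.05132.
\bibitem[Ash26]{Ash26} V.~Ashvinkumar. A deterministic near-linear time approximation algorithm for restricted shortest paths in directed graphs. arXiv:2610.18337, 2026.
\bibitem[AV26]{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem[BC16]{BC16} A.~Bernstein and S.~Chechik. Deterministic decremental single source shortest paths: beyond the $O(mn)$ bound. STOC 2016.
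\bibitem[BKP26]{BKP26} J.~van den Brand, A.~Karczmarz, and A.~Patel. Dynamic distances without matrix inverse. arXiv:2610.28573, 2026.
\bibitem[BN19]{BN19} J.~van den Brand and D.~Nanongkai. Dynamic approximate shortest paths and beyond: subquadratic and worst-case update time. FOCS 2019.
\bibitem[CZ23]{CZ23} S.~Chechik and T.~Zhang. Faster deterministic worst-case fully dynamic all-pairs shortest paths via decremental hop-restricted shortest paths. SODA 2023.
\bibitem[DI04]{DI04} C.~Demetrescu and G.~F. Italiano. A new approach to dynamic all pairs shortest paths. \emph{J. ACM} 51(6), 2004.
\bibitem[DSST89]{DSST89} J.~R. Driscoll, N.~Sarnak, D.~D. Sleator, and R.~E. Tarjan. Making data structures persistent. \emph{J. Comput. Syst. Sci.} 38(1), 1989.
\bibitem[FT87]{FT87} M.~L. Fredman and R.~E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. \emph{J. ACM} 34(3), 1987.
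\bibitem[GK07]{GK07} N.~Garg and J.~K\"onemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. \emph{SIAM J. Comput.} 37(2), 2007.
\bibitem[GRKL01]{GRKL01} A.~Goel, K.~G. Ramakrishnan, D.~Kataria, and D.~Logothetis. Efficient computation of delay-sensitive routes from one source to all destinations. INFOCOM 2001.
\bibitem[Joh77]{Joh77} D.~B. Johnson. Efficient algorithms for shortest paths in sparse networks. \emph{J. ACM} 24(1), 1977.
\bibitem[Kin99]{Kin99} V.~King. Fully dynamic algorithms for maintaining all-pairs shortest paths and transitive closure in digraphs. FOCS 1999.
\bibitem[Mao24]{Mao24} X.~Mao. Fully dynamic all-pairs shortest paths: likely optimal worst-case update time. STOC 2024. arXiv:2306.02662.
\bibitem[NSW17]{NSW17} D.~Nanongkai, T.~Saranurak, and C.~Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. FOCS 2017.
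\bibitem[PVW20]{PVW20} M.~Probst Gutenberg, V.~Vassilevska Williams, and N.~Wein. New algorithms and hardness for incremental single-source shortest paths in directed graphs. STOC 2020. arXiv:2001.10751.
\bibitem[PW20]{PW20} M.~Probst Gutenberg and C.~Wulff-Nilsen. Fully-dynamic all-pairs shortest paths: improved worst-case time and space bounds. SODA 2020. arXiv:2001.10801.
\bibitem[Tho04]{Tho04} M.~Thorup. Fully-dynamic all-pairs shortest paths: faster and allowing negative cycles. SWAT 2004.
\bibitem[Tho05]{Tho05} M.~Thorup. Worst-case update times for fully-dynamic all-pairs shortest paths. STOC 2005.
\bibitem[UY91]{UY91} J.~D. Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM J. Comput.} 20(1), 1991.
\bibitem[Zwi02]{Zwi02} U.~Zwick. All pairs shortest paths using bridging sets and rectangular matrix multiplication. \emph{J. ACM} 49(3), 2002.
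\end{thebibliography}

\end{document}
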